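\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ul}{{\boldsymbol{\lambda}}}
\newcommand{\oV}{\overline{V}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oY}{\overline{\mathcal{Y}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Clifford theory for algebras of tangles and mutation of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

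\begin{abstract}
We let the automorphisms of a Dynkin diagram act on the centraliser algebras of the corresponding quantum group, and we prove that the fixed subalgebra is the span of the Reshetikhin--Turaev invariants of string links. We use this to decide, for every simple Lie algebra and every simple module, whether the associated knot invariant detects Conway mutation. In particular, a coloured HOMFLYPT polynomial distinguishes some pair of mutants if and only if its partition is not a rectangle. We also prove a conjecture of Andersen, Mattes and Reshetikhin on chord diagrams and moduli spaces of flat connections.
\end{abstract}

\section{Introduction}

A simple complex Lie algebra $\g$ and a dominant weight $\lambda$ give a knot invariant $J_\lambda$, constructed from the quantum group of $\g$ and its simple module $V_\lambda$. A classical test of the strength of such an invariant is Conway mutation, in which a tangle with four ends is cut out of a knot, rotated by a half turn and glued back. The coloured Jones polynomials, the HOMFLYPT polynomial and the Kauffman polynomial all fail this test. One would like to know exactly which invariants $J_\lambda$ pass it.

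Morton and Cromwell \cite{MC} proved that $J_\lambda$ is invariant under mutation when $V_\lambda\otimes V_\lambda$ is multiplicity free. Their condition is not necessary, since the adjoint module of $\fsl_N$ violates it and does not detect mutation either (this goes back to the results on $2$-cables in \cite{LL,Pr}). In the other direction, mutants have been distinguished by explicit calculation for some small colours, such as the partitions $(2,1)$, $(3,1)$ and $(4,2)$ in type $A$ \cite{MC,MR,Mo,NRS,Bi}. To our knowledge no general converse was available, even for the coloured HOMFLYPT polynomials. The difficulty is that a multiplicity is of no use unless actual tangles act on the multiplicity space in a sufficiently rich way.

Our purpose is to solve this problem by computing the span of the operators defined by tangles. The idea comes from the work of Jacon and Poulain d'Andecy \cite{JPA} on the Yokonuma--Hecke algebra $Y_{d,n}$. They let $\mathfrak{S}_d$ permute a family of idempotents while fixing the braid generators, identified the image of the braid group algebra with the subalgebra of fixed points, and read off its simple modules from Clifford theory. Under Schur--Weyl duality (see \cite{LPA}), $Y_{d,n}$ corresponds to a sum of $d$ copies of $\mathfrak{gl}_N$, and $\mathfrak{S}_d$ permutes the copies. It is therefore a group of diagram automorphisms. We show that the same picture holds for every semisimple Lie algebra and all colours, once braids are replaced by string links: their span is the subalgebra of the centraliser algebra fixed by the diagram automorphisms (Theorem \ref{th-fixed}). Braids alone span the centraliser only for special modules, such as those of \cite{LZ}.

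The answer to the mutation problem follows (Theorem \ref{th-mut}). Let $G$ be the simply connected group of $\g$, and let $\Gamma_\lambda$ be the group of diagram automorphisms fixing $\lambda$. Then $J_\lambda$ is invariant under mutation if and only if the tensor square of the simple $G$-module of highest weight $\lambda$ is multiplicity free for $G\rtimes\Gamma_\lambda$. For $\fsl_N$ we list all such weights (Theorem \ref{th-A}). Besides the rectangles and the adjoint weight, there is one more family, which seems not to have been noticed: the weights $\omega_k+\omega_{k+1}$ of $\fsl_{2k+1}$. We also treat all coloured HOMFLYPT and Kauffman polynomials.

A second application concerns the moduli space of flat connections on a surface. Andersen, Mattes and Reshetikhin \cite{AMR} attached a function on this space to every coloured chord diagram on the surface. They proved, for most classical groups, that these functions span all the algebraic functions, and conjectured the same for all simple groups. We prove this for every connected semisimple group (Theorem \ref{th-AMR}).

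Besides the idea of \cite{JPA}, we use two known tools: a theorem of Schrijver on invariant tensors \cite{Sc}, and the relation between singular links and Lie algebra weight systems \cite{BL,BN}. We recall the short proofs of both in the form that we need.

Section 2 sets up the action of the diagram automorphisms. In Section 3 we identify the fixed subalgebra and describe its simple modules. The two applications occupy Section 4 (mutation) and Section 5 (surfaces).

\section{Centraliser algebras and action of the diagram automorphisms}

\subsection{Definitions}

\paragraph{Lie algebras.} Let $\g$ be a complex semisimple Lie algebra, with Cartan subalgebra $\mathfrak{h}$, simple roots $\alpha_i$ and fundamental weights $\omega_i$. Let $G$ be the corresponding simply connected group. We fix the invariant form on $\g$ for which the short roots of each simple factor have square length $2$, and write $\Omega\in\g\otimes\g$ for the dual tensor. The group $\Gamma$ of automorphisms of the Dynkin diagram acts on $\g$ by permuting the Chevalley generators. The group $\Aut(\g)$ is the semidirect product of the adjoint group with $\Gamma$, and it preserves the form. For a dominant weight $\lambda$, the simple $\g$-module of highest weight $\lambda$ is denoted $\oV_\lambda$.

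\paragraph{Quantum groups.} Put $q=e^h$ and $\K=\C((h))$. Let $U$ be the Drinfeld--Jimbo quantum group of $\g$ over $\C[[h]]$, generated by $\mathfrak{h}$ and elements $X_i^{\pm}$. Its coproduct is given by
\[\Delta(X_i^{\pm})=X_i^{\pm}\otimes q^{H_i/2}+q^{-H_i/2}\otimes X_i^{\pm}\,,\]
where $H_i\in\mathfrak{h}$ corresponds to $\alpha_i$ under the form, and the elements of $\mathfrak{h}$ are primitive. It is a ribbon Hopf algebra, with $R$-matrix $R$ and pivotal element $q^{2\rho}$. We use the following standard facts. See \cite{CP}; the two symmetries of $R$ follow from the uniqueness of the quasi-$R$-matrix \cite[Theorem 4.1.2]{Lu}.
\begin{itemize}
\item[\textbf{(Q1)}] $R\equiv1\pmod h$ and $R_{21}R\equiv1+2h\Omega\pmod{h^2}$.
\item[\textbf{(Q2)}] Each $\gamma\in\Gamma$ acts on $U$, by permuting the generators, as a Hopf algebra automorphism fixing $R$ and $q^{2\rho}$.
\item[\textbf{(Q3)}] The algebra anti-automorphism $\tau$ which fixes $\mathfrak{h}$ and exchanges $X_i^+$ with $X_i^-$ is a morphism of coalgebras, and $(\tau\otimes\tau)(R)=R_{21}$.
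\end{itemize}
The module $\oV_\lambda$ deforms to a $U$-module $V^h_\lambda$, free over $\C[[h]]$, with a highest weight vector $v_\lambda$. We set $V_\lambda:=\K\otimes V_\lambda^h$. Tensor products of the $V_\lambda$ are semisimple, with the classical multiplicities. For a tuple $\ul=(\lambda_1,\dots,\lambda_n)$ of dominant weights we write $V_\ul:=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$, and similarly $V^h_\ul$ and $\oV_\ul$.

\paragraph{Tangles.} An \emph{$n$-tangle} is a framed tangle in $D^2\times[0,1]$ made of $n$ oriented arcs, each running from one of $n$ marked points at the bottom to one of $n$ marked points at the top. It has no closed component. It is a \emph{string link} if the $i$-th bottom point is joined to the $i$-th top point for every $i$.

Colouring the $i$-th arc of a string link $T$ by $\lambda_i$, the construction of Reshetikhin and Turaev \cite{RT} gives an element $F_\ul(T)\in\End_U(V_\ul)$ which preserves $V^h_\ul$. If all the colours are equal, $F_\ul(T)$ is defined for every $n$-tangle. A positive crossing acts by $\check R=PR$, where $P$ is the flip. We define
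\[\cT_\ul:=\text{the $\K$-span of the $F_\ul(T)$, for $T$ a string link}.\]
This is a subalgebra of $\End_U(V_\ul)$.

\subsection{Action of $\Gamma$ on $\cY_\Lambda$}

Let $\Lambda$ be a finite $\Gamma$-stable set of $n$-tuples of dominant weights. We set
\[\cY_\Lambda:=\bigoplus_{\ul\in\Lambda}\End_U(V_\ul)\,,\qquad \oY_\Lambda:=\bigoplus_{\ul\in\Lambda}\End_\g(\oV_\ul)\,.\]
The unit of the summand indexed by $\ul$ is an idempotent $E_\ul$, and a string link $T$ defines an element $F(T):=(F_\ul(T))_{\ul\in\Lambda}$ of $\cY_\Lambda$.

For $\gamma\in\Gamma$, let $\phi_\gamma:V^h_\lambda\to V^h_{\gamma\lambda}$ be the linear isomorphism defined by $\phi_\gamma(uv_\lambda)=\gamma(u)v_{\gamma\lambda}$ for $u\in U$. Let $\Phi_\gamma:=\phi_\gamma^{\otimes n}$, so that $\Phi_\gamma\Phi_{\gamma'}=\Phi_{\gamma\gamma'}$. We use the same symbols over $\K$ and modulo $h$. For $x=(x_\ul)$ in $\cY_\Lambda$ or in $\oY_\Lambda$, define $\gamma\cdot x$ by
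\begin{equation}\label{action}
(\gamma\cdot x)_{\gamma\ul}:=\Phi_\gamma\,x_\ul\,\Phi_\gamma^{-1}\,.
\end{equation}

\begin{Prop}\label{prop-action}
Formula \eqref{action} defines an action of $\Gamma$ on $\cY_\Lambda$ and on $\oY_\Lambda$ by algebra automorphisms. We have $\gamma\cdot E_\ul=E_{\gamma\ul}$, and $\gamma\cdot F(T)=F(T)$ for every string link $T$.
\end{Prop}
\begin{proof}
Since $\gamma$ commutes with $\Delta$, we have $\Phi_\gamma u=\gamma(u)\Phi_\gamma$ on $V_\ul$ for all $u\in U$. Hence conjugation by $\Phi_\gamma$ maps $\End_U(V_\ul)$ onto $\End_U(V_{\gamma\ul})$, and the same holds modulo $h$. This gives everything except the last assertion.

The operator $F_\ul(T)$ is a composite of crossings, cups and caps, which are expressed through $R$, $q^{2\rho}$ and the canonical pairings. By (Q2), the maps $\phi_\gamma$, and their inverse transposes on the dual modules, intertwine each of these pieces with the corresponding piece for the colours $\gamma\ul$. Thus $\Phi_\gamma F_\ul(T)=F_{\gamma\ul}(T)\Phi_\gamma$.
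\end{proof}

\section{The subalgebra of fixed points}

\subsection{Chord diagrams}

A \emph{chord diagram on $n$ strands} consists of $n$ oriented intervals and finitely many disjoint pairs of points on them, called chords. Its \emph{weight} $w(D)\in U(\g)^{\otimes n}$ is obtained by placing the two factors of $\Omega$ at the two ends of each chord and multiplying along each interval. We also write $w(D)$ for the image of the weight in $\oY_\Lambda$.

The following lemma is a special case of the results of \cite{Sc}.

\begin{lemma}\label{lem-Sc}
Let $E$ be a real Euclidean space, let $f\in E^{\otimes3}$, and let $H$ be the stabiliser of $f$ in $O(E)$. Then $(E^{\otimes m})^H$ is spanned by the tensors obtained from tensor products of copies of $f$ and of the metric by permutations and contractions.
\end{lemma}
\begin{proof}
Let $Z\cong O(E)/H$ be the orbit of $f$. Evaluation at $f$ identifies the space of continuous $O(E)$-equivariant maps $Z\to E^{\otimes m}$ with $(E^{\otimes m})^H$. By the Stone--Weierstrass theorem and averaging over $O(E)$, the restrictions of equivariant polynomial maps $E^{\otimes 3}\to E^{\otimes m}$ are dense in this space. The space is finite-dimensional, so they fill it.

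An equivariant polynomial map which is homogeneous of degree $s$ is given by an $O(E)$-invariant element of $E^{\otimes(3s+m)}$. By Weyl's first fundamental theorem, this element is a combination of permuted tensor powers of the metric. Evaluating at $f$ gives the result.
\end{proof}

\begin{Prop}\label{prop-chord}
The weights of the chord diagrams on $n$ strands span $\oY_\Lambda^{\,\Gamma}$.
\end{Prop}
\begin{proof}
The weights are fixed by $\Aut(\g)$, so they lie in $\oY_\Lambda^{\,\Gamma}$. For the converse, consider the maps
\[\bigoplus_{m_1,\dots,m_n\geq0}\g^{\otimes m_1}\otimes\dots\otimes\g^{\otimes m_n}\ \longrightarrow\ U(\g)^{\otimes n}\ \longrightarrow\ \bigoplus_{\ul\in\Lambda}\End_\C(\oV_\ul)\,.\]
The first one is multiplication, and it is surjective. The second one is surjective because the $\oV_\ul$ are pairwise non-isomorphic simple $U(\g)^{\otimes n}$-modules. Both maps are equivariant for the reductive group $G\rtimes\Gamma$, which acts on the last space by conjugation and by \eqref{action}. So every element of $\oY_\Lambda^{\,\Gamma}$ is a sum of images of $\Aut(\g)$-invariant tensors in spaces $\g^{\otimes m}$, where $m=m_1+\dots+m_n$.

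Apply Lemma \ref{lem-Sc} to a compact real form $E$ of $\g$, with the negative of the invariant form as metric, and to $f(x,y,z)=([x,y],z)$. The stabiliser of $f$ is the automorphism group of the Lie algebra $E$, which is Zariski dense in $\Aut(\g)$. Hence $(\g^{\otimes m})^{\Aut(\g)}$ is spanned by the tensors of graphs with $m$ univalent vertices and any number of trivalent vertices, each trivalent vertex carrying $f$.

The image of such a tensor in $U(\g)^{\otimes n}$ is obtained by attaching the univalent vertices to the $n$ strands. A connected component without univalent vertices contributes a scalar. If another component has a trivalent vertex, then it has one joined to a strand by an edge. The relation $[x,y]=xy-yx$ in $U(\g)$ then expresses the image as a difference of images of two graphs with one trivalent vertex fewer. By induction we obtain a combination of weights of chord diagrams.
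\end{proof}

The next lemma is the standard computation of the leading term of a quantum invariant \cite{BL,BN}.

\begin{lemma}\label{lem-sing}
Let $D$ be a chord diagram on $n$ strands with $m$ chords. There is an integral combination $T_D$ of string links such that, for every $\ul$, the operator $(2h)^{-m}F_\ul(T_D)$ preserves $V^h_\ul$ and reduces to $w(D)$ modulo $h$.
\end{lemma}
\begin{proof}
Draw a singular string link with $m$ double points whose chord diagram is $D$, with both branches directed upwards at each double point. Let $T_D$ be the alternating sum of its $2^m$ resolutions, with the blackboard framing. By (Q1), each double point contributes $P(R-R_{21}^{-1})\equiv2hP\Omega\pmod{h^2}$. Modulo $h$, the other crossings, the cups and the caps become the usual flips, coevaluations and evaluations of $\g$-modules. The coefficient of $(2h)^m$ is therefore $w(D)$.
\end{proof}

\subsection{Subalgebra $\cY_\Lambda^{\Gamma}$}

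We can now prove the counterpart of \cite[Proposition 4.2]{JPA}.

\begin{Th}\label{th-fixed}
The fixed subalgebra $\cY_\Lambda^\Gamma$ is the $\K$-span of the elements $F(T)$, where $T$ runs over the string links on $n$ strands.
\end{Th}
\begin{proof}
By Proposition \ref{prop-action} the span is contained in $\cY_\Lambda^\Gamma$, so it is enough to compare dimensions. Put $r:=\dim_\C\oY_\Lambda^{\,\Gamma}$ and $L:=\bigoplus_{\ul\in\Lambda}\End_{\C[[h]]}(V^h_\ul)$.

The intersection $L\cap\cY_\Lambda^\Gamma$ is a direct summand of $L$, of rank $\dim_\K\cY_\Lambda^\Gamma$. Its reduction modulo $h$ is therefore a subspace of $L/hL$ of this dimension, and it is contained in $\oY_\Lambda^{\,\Gamma}$. Hence $\dim_\K\cY_\Lambda^\Gamma\leq r$.

By Proposition \ref{prop-chord}, there are $r$ chord diagrams whose weights form a basis of $\oY_\Lambda^{\,\Gamma}$. Lemma \ref{lem-sing} lifts these weights to $r$ elements of $L$ which lie in the span of the $F(T)$. They are linearly independent over $\K$, since their reductions are linearly independent over $\C$.
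\end{proof}

Let $\Gamma_\ul$ be the stabiliser of $\ul$ in $\Gamma$. If $\Lambda$ is the orbit of $\ul$, multiplication by $E_\ul$ identifies $\cY_\Lambda^\Gamma$ with the $\Gamma_\ul$-fixed part of $\End_U(V_\ul)$. So Theorem \ref{th-fixed} gives
\begin{equation}\label{eq-T}
\cT_\ul=\End_U(V_\ul)^{\Gamma_\ul}\,.
\end{equation}
In the same way, Proposition \ref{prop-chord} shows that the weights of chord diagrams span $\End_\g(\oV_\ul)^{\Gamma_\ul}$.

One closed component is enough to break the symmetry. Fix a dominant weight $\kappa$ in the root lattice whose coefficients on the $\omega_i$ are pairwise distinct.

\begin{Cor}\label{cor-closed}
Let $\ul$ be any $n$-tuple of dominant weights.
\begin{itemize}
\item[\textbf{(i)}] The algebra $\End_U(V_\ul)$ is spanned by the invariants of the tangles obtained from string links coloured by $(\ul,\kappa)$ by closing the last strand.
\item[\textbf{(ii)}] The algebra $\End_\g(\oV_\ul)$ is spanned by the partial traces over $\oV_\kappa$ of the weights of chord diagrams on $n+1$ strands, acting on $\oV_\ul\otimes\oV_\kappa$.
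\end{itemize}
\end{Cor}
\begin{proof}
The stabiliser of $(\ul,\kappa)$ is trivial. By \eqref{eq-T}, for every $x\in\End_U(V_\ul)$, the operator $x\otimes1$ on $V_\ul\otimes V_\kappa$ is a combination of invariants of string links. Closing the last strand gives $x$ multiplied by the quantum dimension of $V_\kappa$, which is non-zero. The proof of (ii) is the same.
\end{proof}

\subsection{Clifford theory}

Let $M_\mu\subset V_\ul$ and $\oM_\mu\subset\oV_\ul$ be the spaces of highest weight vectors of weight $\mu$. For $\gamma\in\Gamma_\ul$, the map $\Phi_\gamma$ sends $M_\mu$ to $M_{\gamma\mu}$. Thus the inertia subgroup $\Gamma_{\ul,\mu}:=\{\gamma\in\Gamma_\ul\mid\gamma\mu=\mu\}$ acts on $M_\mu$, and likewise on $\oM_\mu$. We decompose
\[M_\mu=\bigoplus_{S\in\operatorname{Irr}(\Gamma_{\ul,\mu})}M_{\mu,S}\otimes S\,.\]

\begin{Prop}\label{prop-cliff}
We have $\cT_\ul\cong\bigoplus_{\mu}\bigoplus_S\End_\K(M_{\mu,S})$, where $\mu$ runs over representatives of the $\Gamma_\ul$-orbits of dominant weights. The dimension of $M_{\mu,S}$ is the multiplicity of $S$ in $\oM_\mu$. In particular, the following are equivalent:
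\begin{itemize}
\item[\textbf{(a)}] $\cT_\ul$ is commutative;
\item[\textbf{(b)}] every $\oM_\mu$ is a multiplicity free $\Gamma_{\ul,\mu}$-module;
\item[\textbf{(c)}] $\oV_\ul$ is a multiplicity free $G\rtimes\Gamma_\ul$-module.
\end{itemize}
\end{Prop}
\begin{proof}
We have $\End_U(V_\ul)=\bigoplus_\mu\End_\K(M_\mu)$, and $\Gamma_\ul$ permutes the summands. A fixed element is determined by one component in each orbit, and the only condition on this component is that it commutes with $\Gamma_{\ul,\mu}$. Together with \eqref{eq-T}, this gives the decomposition of $\cT_\ul$.

The reduction of $M_\mu\cap V^h_\ul$ modulo $h$ is contained in $\oM_\mu$ and has the same dimension, so it equals $\oM_\mu$. The trace of an operator of finite order is a sum of roots of unity, hence does not depend on $h$. So $M_\mu$ and $\oM_\mu$ have the same character. This proves the assertion on dimensions and the equivalence of (a) and (b). Finally, the argument of the first paragraph gives the same matrix decomposition for $\End_{G\rtimes\Gamma_\ul}(\oV_\ul)$, which is commutative exactly when (c) holds.
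\end{proof}

\section{Mutation of knots}

In this section $\g$ is simple, $\lambda$ is a dominant weight and $\ul=(\lambda,\lambda)$. We abbreviate $V=V_\lambda$, $F=F_\ul$, $\cT=\cT_\ul$, $\Gamma_\lambda=\Gamma_\ul$ and $\Gamma_{\lambda,\mu}=\Gamma_{\ul,\mu}$. The invariant $J_\lambda(K)$ is the Reshetikhin--Turaev invariant of the $0$-framed knot $K$ coloured by $V$.

\subsection{A criterion}

Let $\sigma$ be the positive crossing on two strands. For a $2$-tangle $T$, let $T^*$ be the $2$-tangle obtained by rotating $T$ through $\pi$ about the horizontal axis in the plane of the diagram, and then reversing both arcs.

An oriented knot with a sphere meeting it transversally in four points can be presented as the closure of a product $ST$ of two $2$-tangles, where $T$ is the part inside the sphere. Its three Conway \emph{mutants} along this sphere are the closures of
\begin{equation}\label{eq-mutants}
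S\,\sigma T\sigma^{-1}\,,\qquad S\,T^*\,,\qquad S\,\sigma T^*\sigma^{-1}\,,
\end{equation}
since conjugation by $\sigma$ is the rotation about the vertical axis. These operations preserve the writhe. Hence $J_\lambda$ takes the same value on the knot and on a mutant if and only if the corresponding operators on $V\otimes V$ have the same quantum trace $\tr_q$.

\begin{Th}\label{th-mut}
The following are equivalent:
\begin{itemize}
\item[\textbf{(i)}] $J_\lambda(K)=J_\lambda(K')$ for all pairs of mutant knots $K,K'$;
\item[\textbf{(ii)}] the algebra $\cT$ is commutative;
\item[\textbf{(iii)}] $\oV_\lambda\otimes\oV_\lambda$ is a multiplicity free $G\rtimes\Gamma_\lambda$-module.
\end{itemize}
\end{Th}

\begin{Rem}$\ $
\begin{itemize}
\item[\textbf{(i)}] Suppose that $\Gamma_\lambda$ is trivial, as is always the case in types $B$, $C$, $E_7$, $E_8$, $F_4$ and $G_2$. Then the implication from (iii) to (i) is the theorem of Morton and Cromwell, and we obtain its converse. The weights satisfying (iii) can in this case be read from Stembridge's classification \cite{St}.
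\item[\textbf{(ii)}] If $\Gamma_\lambda$ is not trivial, then $\g$ has type $A$, $D$ or $E_6$. Type $A$ is worked out below. In the other two types, condition (iii) is a finite computation for each $\lambda$, but we do not tabulate the answers.
\item[\textbf{(iii)}] When (iii) fails, the proof shows that a distinguished pair of mutants exists. It does not say that a given pair, such as the Conway and Kinoshita--Terasaka knots, is distinguished.
\end{itemize}
\end{Rem}

\paragraph{Proof of the theorem.} We first express $T\mapsto T^*$ algebraically. The module $V$ carries a unique non-degenerate symmetric bilinear form such that $(v_\lambda,v_\lambda)=1$ and $(uv,v')=(v,\tau(u)v')$ for all $u\in U$. By (Q3), the product form on $V^{\otimes m}$ has the same contravariance property. Since $\tau$ commutes with $\Gamma$, uniqueness shows that $\phi_\gamma$ is an isometry for $\gamma\in\Gamma_\lambda$. We write $x^t$ for the adjoint of an operator $x$ on $V^{\otimes m}$.

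\begin{lemma}\label{lem-adj}
For every $2$-tangle $T$, we have $F(T)\in\cT$ and $F(T^*)=F(T)^t$.
\end{lemma}
\begin{proof}
By (Q2), $\check R=F(\sigma)$ commutes with $\Gamma_\lambda$. So $\check R^{\pm1}\in\cT$ by \eqref{eq-T}. Either $T$ or $\sigma^{-1}T$ is a string link, which gives the first assertion.

A change of framing multiplies $F(T)$ and $F(T^*)$ by the same scalar. By Alexander's theorem for tangles, we may therefore assume that $T$ is obtained from a braid $\beta$ on $m$ strands by closing the last $m-2$ strands on the right. Then $T^*$ is obtained in the same way from the braid $\beta'$ given by the word of $\beta$ read backwards. By (Q3) we have $\check R^t=R_{21}P=\check R$. So the operators $b$ and $b'$ of $\beta$ and $\beta'$ on $V^{\otimes m}$ satisfy $b'=b^t$.

Let $k$ be the operator acting by the pivotal element on each of the last $m-2$ factors, and let $\operatorname{ptr}$ be the ordinary partial trace over these factors. The operator $k$ is self-adjoint and acts only on the traced factors. Hence
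\[F(T)^t=\operatorname{ptr}(bk)^t=\operatorname{ptr}(kb')=\operatorname{ptr}(b'k)=F(T^*)\,.\qedhere\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-mut}]
The equivalence of (ii) and (iii) is part of Proposition \ref{prop-cliff}.

Assume (i). On $\End_U(V\otimes V)=\bigoplus_\mu\End_\K(M_\mu)$, the quantum trace is the sum of the ordinary traces weighted by the non-zero quantum dimensions of the $V_\mu$. So the form $(x,y)\mapsto\tr_q(xy)$ is non-degenerate. It is $\Gamma_\lambda$-invariant, so its restriction to the fixed subspace $\cT$ is non-degenerate as well.

Let $T$ and $T'$ be string links. The closure of $\sigma T'T$ is a knot, and the closure of $\sigma T'T^*$ is one of its mutants. Therefore
\[\tr_q\bigl(\check R\,F(T')\,(F(T)-F(T^*))\bigr)=0\,.\]
As $T'$ varies, the elements $\check R\,F(T')$ span $\cT$. It follows that $F(T)=F(T^*)=F(T)^t$. Thus every element of $\cT$ is self-adjoint, and $xy=(xy)^t=y^tx^t=yx$ for all $x,y\in\cT$. This proves (ii).

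Assume (ii). By \eqref{eq-mutants} and Lemma \ref{lem-adj}, it is enough to show that every $x\in\cT$ is self-adjoint. By Proposition \ref{prop-cliff}, each $M_\mu$ is a direct sum of pairwise non-isomorphic simple $\Gamma_{\lambda,\mu}$-modules. The group $\Gamma_{\lambda,\mu}$ is trivial or isomorphic to $\mathfrak{S}_2$ or $\mathfrak{S}_3$, because a weight of $D_4$ fixed by an element of order $3$ is fixed by all of $\Gamma$. Its simple modules are therefore self-dual. Since it acts by isometries, distinct simple summands of $M_\mu$ are orthogonal.

If $v,v'$ are highest weight vectors and $u\in U$, then contravariance and the triangular decomposition of $U$ show that $(v,uv')$ is a multiple of $(v,v')$. Moreover $(v,v')=0$ if the weights differ. Consequently $V\otimes V$ is the orthogonal direct sum of the submodules generated by the simple summands of the various $M_\mu$. By Schur's lemma, $x$ acts by a scalar on each of these submodules. Hence $x^t=x$.
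\end{proof}

\subsection{The case of $\fsl_N$}

Let $\g=\fsl_N$. For $N\geq3$, the group $\Gamma$ is generated by the involution $\gamma:\omega_i\mapsto\omega_{N-i}$, and the weights fixed by $\gamma$ are called self-dual. Let $c_{\lambda\lambda'}^\mu$ be the multiplicity of $\oV_\mu$ in $\oV_\lambda\otimes\oV_{\lambda'}$. We use the same notation for Littlewood--Richardson coefficients.

\begin{Th}\label{th-A}
For $\g=\fsl_N$, the invariant $J_\lambda$ takes the same value on all pairs of mutant knots if and only if one of the following holds:
\begin{itemize}
\item[\textbf{(i)}] $\lambda=m\omega_k$ for some $m\geq0$ and some $k$;
\item[\textbf{(ii)}] $\lambda=\omega_1+\omega_{N-1}$;
\item[\textbf{(iii)}] $N=2k+1$ and $\lambda=\omega_k+\omega_{k+1}$.
\end{itemize}
\end{Th}

The first member of the family (iii) which is not of the form (ii) is the $75$-dimensional module of $\fsl_5$. We begin with some lower bounds on multiplicities.

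\begin{lemma}\label{lem-mult}$\ $
\begin{itemize}
\item[\textbf{(a)}] If $c_{\eta\eta'}^{\nu}\neq0$, then $c_{\lambda+\eta,\lambda'+\eta'}^{\mu+\nu}\geq c_{\lambda\lambda'}^\mu$.
\item[\textbf{(b)}] If $c_{\lambda\lambda'}^\mu\geq2$, then $c_{j\lambda,j\lambda'}^{j\mu}\geq j+1$ for all $j\geq1$.
\item[\textbf{(c)}] Let $a<b$ and $\beta=\alpha_a+\dots+\alpha_b$. If the coefficients of $\omega_a$ and $\omega_b$ in $\lambda$ are both at least $j\geq1$, then $c_{\lambda\lambda}^{2\lambda-j\beta}\geq j+1$.
\end{itemize}
\end{lemma}
\begin{proof}
With the Cartan product, $\bigoplus_{\lambda,\lambda'}\oV_\lambda\otimes\oV_{\lambda'}$ is the ring of regular functions on the square of the basic affine space of $G$, so it is a domain. The highest weight vectors span a subring graded by triples $(\lambda,\lambda',\mu)$, and the graded pieces have dimensions $c_{\lambda\lambda'}^\mu$. This gives (a). If $x$ and $y$ are linearly independent elements of one graded piece, then $x^j,x^{j-1}y,\dots,y^j$ are linearly independent, since a binary form is a product of linear forms. This gives (b).

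For (c), put $\eta=\omega_a+\omega_b$. The vectors of weight $2\eta-\beta$ in $\oV_\eta\otimes\oV_\eta$ lie in the tensor square of the submodule generated by the highest weight vector under the subalgebra $\fsl_{b-a+2}$ with simple roots $\alpha_a,\dots,\alpha_b$. They are killed by the other simple root vectors. This submodule is the adjoint module of $\fsl_{b-a+2}$, which occurs twice in its tensor square because $b-a+2\geq3$. Hence $c_{\eta\eta}^{2\eta-\beta}=2$. Now apply (b), and then (a) with the triple $(\lambda-j\eta,\lambda-j\eta,2\lambda-2j\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-A}]
The tensor square of a module with rectangular highest weight is multiplicity free \cite{St}. This settles case (i), and in particular $N=2$. From now on, $\lambda$ has at least two non-zero coefficients. If $\lambda$ is not self-dual, then $\Gamma_\lambda$ is trivial, and $J_\lambda$ detects mutation by Lemma \ref{lem-mult}(c) and Theorem \ref{th-mut}.

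Let $\lambda$ be self-dual. By Theorem \ref{th-mut} and Proposition \ref{prop-cliff}, $J_\lambda$ is invariant under mutation if and only if the following condition holds:
\begin{equation}\label{eq-cond}
\text{if $c_{\lambda\lambda}^\mu\geq2$, then $\mu$ is self-dual, $c_{\lambda\lambda}^\mu=2$, and $\Phi_\gamma$ has trace $0$ on $\oM_\mu$.}
\end{equation}
Suppose that $\lambda$ has non-zero coefficients at $a<b$ with $a+b\neq N$. Then the weight $2\lambda-\beta$ of Lemma \ref{lem-mult}(c) is not self-dual, and \eqref{eq-cond} fails. We are left with $\lambda=m(\omega_k+\omega_{N-k})$, where $l:=N-2k\geq1$. If $m\geq2$, Lemma \ref{lem-mult}(c) gives a multiplicity at least $3$, and \eqref{eq-cond} fails again.

So let $m=1$. The partition of $\lambda$ has two columns, of heights $k+l$ and $k$. Littlewood--Richardson coefficients are invariant under conjugation of partitions. The multiplicities in $\oV_\lambda\otimes\oV_\lambda$ are therefore the numbers $c_{(k+l,k),(k+l,k)}^{\nu}$, where $\nu=(\nu_1,\dots,\nu_4)$ satisfies $\nu_1\leq N$. The corresponding weight is $\mu=\omega_{\nu_1}+\dots+\omega_{\nu_4}$, with $\omega_0=\omega_N=0$. Three cases remain.
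\begin{itemize}
\item Let $k\geq2$ and $l\geq2$. Since $c_{(2,1),(2,1)}^{(3,2,1)}=2$, Lemma \ref{lem-mult}(b) gives $c_{(4,2),(4,2)}^{(6,4,2)}\geq3$. Using Lemma \ref{lem-mult}(a), add $k-2$ times the triple $((1,1),(1,1),(2,2))$ and $l-2$ times the triple $((1),(1),(1,1))$. We get a multiplicity at least $3$ for $\nu=(N,N-2,2)$, so \eqref{eq-cond} fails.

\item Let $k=1$, so that $\oV_\lambda=\g$. The only repeated constituent of $\g\otimes\g$ is $\g$, which occurs twice. The two projections are the bracket and the traceless part of $xy+yx$. The outer automorphism sending a matrix to the negative of its transpose preserves the first one and changes the sign of the second. So \eqref{eq-cond} holds.

\item Let $l=1$, so that $N=2k+1$. Consider a Littlewood--Richardson tableau of shape $\nu/(k+1,k)$ and content $(k+1,k)$, and let $a_i$ be the number of entries $1$ in row $i$. We have $a_1=\nu_1-k-1$, and row $4$ consists of entries $2$, each lying below an entry $1$. So the tableau is determined by $a_2$. An entry $1$ in row $2$ can only be in column $k+1$. Hence $a_2\leq1$, and the multiplicity is at most $2$.

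If $a_2=1$, then $\nu_4\leq a_3=N-\nu_1$. If $a_2=0$, the lattice condition for the $k-\nu_4$ entries $2$ in rows $2$ and $3$ gives $k-\nu_4\leq a_1$, that is, $\nu_1+\nu_4\geq N$. Multiplicity $2$ thus forces $\nu_1+\nu_4=N$. Then also $\nu_2+\nu_3=N$, and $\mu$ is self-dual.

It remains to compute the trace $t_\mu$ of $\Phi_\gamma$ on $\oM_\mu$ for self-dual $\mu$. Let $\chi_\mu$ be the twining character of $\oV_\mu$, which records the traces of $\phi_\gamma$ on the weight spaces of self-dual weights. Computing the traces of $\Phi_\gamma$ on the weight spaces of $\oV_\lambda\otimes\oV_\lambda$ gives $\chi_\lambda^2=\sum_\mu t_\mu\chi_\mu$. We use Jantzen's theorem (see \cite{KLP}): if $\mu=\sum_{i\leq k}m_i(\omega_i+\omega_{N-i})$, then $\chi_\mu$ is the character of the simple $\mathfrak{sp}_{2k}$-module of highest weight $\sum_im_i\varpi_i$, where the $\varpi_i$ are the fundamental weights of $\mathfrak{sp}_{2k}$. So the $t_\mu$ are the multiplicities in the tensor square of the module of highest weight $\varpi_k$. This tensor square is multiplicity free \cite{St}, whence $t_\mu\in\{0,1\}$. An involution of a plane has even trace, so $t_\mu=0$ whenever $c_{\lambda\lambda}^\mu=2$. Thus \eqref{eq-cond} holds.\qedhere
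\end{itemize}
\end{proof}

\subsection{Coloured HOMFLYPT and Kauffman polynomials}

Let $\lambda$ be a non-empty partition. The HOMFLYPT polynomial coloured by $\lambda$ is the two-variable knot invariant which specialises to $J_\lambda$ for $\fsl_N$, for all large $N$, and it is determined by these specialisations. The Kauffman polynomial coloured by $\lambda$ is related in the same way to the Lie algebras $\mathfrak{so}_{2N+1}$.

\begin{Cor}$\ $
\begin{itemize}
\item[\textbf{(i)}] The HOMFLYPT polynomial coloured by $\lambda$ distinguishes some pair of mutant knots if and only if $\lambda$ is not a rectangle.
\item[\textbf{(ii)}] The Kauffman polynomial coloured by $\lambda$ distinguishes some pair of mutant knots if and only if $\lambda$ has at least two rows and at least two columns.
\end{itemize}
\end{Cor}
\begin{proof}
If $N$ is more than twice the number of rows of $\lambda$, then $\lambda$ is not a self-dual weight of $\fsl_N$. So (i) follows from Theorem \ref{th-A}.

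For $\mathfrak{so}_{2N+1}$ the group $\Gamma$ is trivial. For large $N$, by the Newell--Littlewood formula \cite{Ko}, the multiplicity of $\oV_\nu$ in $\oV_\lambda\otimes\oV_\lambda$ is the coefficient of the Schur function $s_\nu$ in $\sum_\alpha s_{\lambda/\alpha}^2$. If $\lambda$ is a row or a column, this sum is multiplicity free by the Pieri rule. If $\lambda$ is not a rectangle, the term $s_\lambda^2$ has a multiplicity by Lemma \ref{lem-mult}(c). If $\lambda$ is a rectangle with at least two rows and two columns, then $s_{(2)}$ and $s_{(1,1)}$ both occur among the $s_{\lambda/\alpha}$, and both their squares contain $s_{(2,2)}$. Theorem \ref{th-mut} now gives (ii).
\end{proof}

\section{Chord diagrams on surfaces}

In this section $G$ is any connected complex semisimple group with Lie algebra $\g$, not necessarily simply connected. The weight $\kappa$ of Corollary \ref{cor-closed} lies in the root lattice, so $\oV_\kappa$ is a $G$-module.

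\subsection{Functions on moduli spaces}

Let $\Sigma$ be a compact connected oriented surface, possibly with boundary. The algebraic functions on the moduli space of flat $G$-connections on $\Sigma$ form the ring
\[\mathcal{O}(\Sigma,G):=\C[\Hom(\pi_1\Sigma,G)]^G\,.\]

We recall the construction of \cite{AMR}. A \emph{coloured chord diagram on $\Sigma$} is a finite union of oriented circles, each labelled by a finite-dimensional $G$-module, together with finitely many chords and a continuous map to $\Sigma$ which is constant on each chord. Given a flat connection, put its holonomy on each arc between consecutive ends of chords, put $\Omega$ on each chord, and take the trace along each circle. This defines an element of $\mathcal{O}(\Sigma,G)$.

Diagrams without chords give the products of characters of holonomies, and these do not span $\mathcal{O}(\Sigma,G)$ in general \cite{Si}. For simple $G$, the following statement was conjectured in \cite{AMR}.

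\begin{Th}\label{th-AMR}
The functions of the coloured chord diagrams on $\Sigma$ span $\mathcal{O}(\Sigma,G)$.
\end{Th}
\begin{proof}
Choose loops $\ell_1,\dots,\ell_n$, based at an interior point $p$, which generate $\pi_1\Sigma$. They embed $\Hom(\pi_1\Sigma,G)$ in $G^n$ as a closed subscheme. Since $G$ is reductive, the restriction $\C[G^n]^G\to\mathcal{O}(\Sigma,G)$ is surjective. By the Peter--Weyl theorem, $\C[G^n]^G$ is spanned by the functions
\[f_x(g_1,\dots,g_n)=\tr_{\oV_\ul}\bigl(x\circ(g_1\otimes\dots\otimes g_n)\bigr)\,,\]
where $\ul$ is an $n$-tuple of dominant weights of $G$ and $x\in\End_\g(\oV_\ul)$.

By Corollary \ref{cor-closed}(ii), we may assume that $x$ is the partial trace over $\oV_\kappa$ of $w(D)$, for a chord diagram $D$ on $n+1$ strands. Map all of $D$ to the point $p$. Close its $i$-th strand along $\ell_i$ for $i\leq n$, and close its last strand along the constant loop. Colour the resulting circles by $\oV_{\lambda_1},\dots,\oV_{\lambda_n},\oV_\kappa$. The function of this chord diagram on $\Sigma$ is the restriction of $f_x$.
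\end{proof}

\subsection{Skein modules}

There is also a quantum version. Let $M$ be a connected oriented $3$-manifold. Its $G$-skein module over $\K$ is spanned by the ribbon graphs in $M$ coloured by finite direct sums of modules $V_\lambda$, with $\lambda$ a dominant weight of $G$. The relations are all the linear relations which hold between Reshetikhin--Turaev invariants inside a ball (see \cite{GJS}).

\begin{Cor}
The $G$-skein module of $M$ over $\K$ is spanned by framed oriented links coloured by simple modules.
\end{Cor}
\begin{proof}
By semisimplicity, it is enough to consider a graph whose edges have simple colours. Move all its coupons into one ball. After an isotopy, the arcs of the graph outside the ball leave it at the top and return at the bottom in the same order. The part inside the ball then evaluates to an element of some $\End_U(V_\ul)$. By Corollary \ref{cor-closed}(i), this element is a combination of tangles without coupons. Substituting these tangles gives a combination of links.
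\end{proof}

\end{document}
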